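\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ctop}{c_{\mathrm{top}}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
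\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\wt}{\widetilde}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title{Smooth irreducible representatives in algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ over an infinite field, and let $0<2d<n$. We prove that every class in $\Omega_d(X)$ is the difference of two smooth irreducible subvarieties, which can be taken transverse to given smooth subvarieties. More generally, every finite subset of $\Omega_d(X)$ has a translate consisting of classes of such subvarieties. This strengthens theorems of Huang and of Koll\'ar and Voisin. Over $\bbC$, the conclusion fails on every $X$ once $2d\geq n$. For $2d=n$, we compute the quotient of $\Omega_d(X)$ by the smoothable classes, integrally when $d\leq 2$, and rationally when $d=3$ or when the Chow ring has a Lefschetz property.
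\end{abstract}

\maketitle

\section{Introduction}

The base field $k$ is infinite, and has any characteristic unless we specify otherwise. The letter $X$ always denotes a smooth projective geometrically irreducible variety of dimension $n$ over $k$.

\subsection{Smooth representatives of algebraic cycles}

A class in the Chow group $\CH_d(X)$ or in the algebraic cobordism group $\Omega_d(X)$ is \emph{smoothable} if it is an integral combination of classes of smooth closed subvarieties. We write $\Omega_d(X)_\sm$ for the group of smoothable classes in $\Omega_d(X)$. The study of this notion goes back to Borel and Haefliger \cite{BH}, and the first non-smoothable cycles were found in \cite{HRT}. Benoist \cite[Theorem 0.3]{Ben} constructs non-smoothable cycles whenever $2d\geq n$ and $n-d+1$ has at least three nonzero binary digits.

On the positive side, Hironaka \cite{Hir} smooths cycles with $2d<n$ and $d\leq 3$, and Kleiman \cite{Kle} smooths a multiple of any cycle with $2d\leq n+1$. Koll\'ar and Voisin \cite[Theorem 1.2]{KV} prove that all of $\CH_d(X)$ is smoothable in characteristic $0$ when $2d<n$. Koll\'ar \cite[Theorem 39]{Kol} extends this to infinite perfect fields of characteristic $p\geq n-d$. Huang has recently lifted the theorem to cobordism.

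\begin{thm}[{\cite[Theorem 1.2]{Hua}}]\label{thm: Huang}
If $k$ has characteristic $0$ and $2d<n$, then $\Omega_d(X)=\Omega_d(X)_\sm$.
\end{thm}

This result does not bound the number of irreducible subvarieties needed to write a class, and does not say how they meet other subvarieties. Our main theorem settles both points.

\begin{thm}[Theorem \ref{thm: main}]\label{intro: main}
Suppose that $0<2d<n$, and let $\alpha_1,\dots,\alpha_s\in\Omega_d(X)$. There exist $\beta,\gamma\in\Omega_d(X)$ such that, for all integers $\ell\geq 0$ and $m_1,\dots,m_s\in[-\ell,\ell]$, the element
\[
\beta+\ell\gamma+m_1\alpha_1+\dots+m_s\alpha_s
\]
is the class of a smooth geometrically irreducible closed subvariety of $X$. This subvariety can be chosen transverse to any finite collection of smooth subvarieties of $X$.

In particular, every class in $\Omega_d(X)$ is the difference of the classes of two disjoint smooth geometrically irreducible subvarieties.
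\end{thm}

For example, let the $\alpha_i$ be a basis of the lattice $\Omega_d(\bbP^n_\bbC)$. Then the classes of smooth irreducible subvarieties have positive lower density in this lattice. In characteristic $0$, the transversality statement also solves Kleiman's strong smoothability problem for $\CH_d(X)$ with integral coefficients when $2d<n$. This problem is left open in the introduction of \cite{KV}, except for abelian varieties.

Theorem \ref{thm: main} covers the whole range $0<d<n$. It produces morphisms which are embeddings outside a subset of dimension at most $2d-n$. Both this bound and the hypothesis $2d<n$ above are optimal, with no arithmetic condition.

\begin{thm}[Theorem \ref{thm: sharp}]\label{intro: sharp}
Let $k=\bbC$, $d\geq 1$ and $2d\geq n$.
\begin{enumerate}
\item For every $X$, some class in $\Omega_d(X)$ is not a difference of two smooth subvarieties. If $2d>n$, no nonzero multiple of this class is smoothable.
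\item If $d<n$, there is an $X$ such that $\Omega_d(X)$ is not generated by morphisms which are embeddings outside a subset of dimension $<2d-n$.
\end{enumerate}
\end{thm}

Thus, over $\bbC$ and for $d\geq1$, the equality $\Omega_d(X)=\Omega_d(X)_\sm$ always holds for $2d<n$ and never holds for $2d>n$. In the remaining case the answer involves the subgroup $R(X)\subseteq\CH_0(X)$ generated by products of two elements of $\CH^d(X)$.

\begin{thm}[Theorems \ref{thm: rational} and \ref{thm: integral}]\label{intro: middle}
Let $k=\bbC$ and $n=2d>0$.
\begin{enumerate}
\item If $d\leq 2$, then $\Omega_d(X)/\Omega_d(X)_\sm\cong\CH_0(X)/R(X)$.
\item There is a surjection $(\Omega_d(X)/\Omega_d(X)_\sm)_\bbQ\ra(\CH_0(X)/R(X))_\bbQ$, and it is bijective if $d\leq 3$.
\item If a divisor class $h$ satisfies $\CH^{d+j}(X)_\bbQ=h^j\CH^d(X)_\bbQ$ for all $j\geq 0$, then every class in $\Omega_d(X)$ has a nonzero smoothable multiple.
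\end{enumerate}
\end{thm}

The hypothesis of (3) holds for flag varieties and toric varieties, by the hard Lefschetz theorem. Our description of the middle dimension is not complete. We do not know whether the map in (2) is always injective for $d\geq 4$, and we do not determine the integral quotient for $d\geq 3$.

\subsection{The strategy of Koll\'ar, Voisin and Huang}

The proofs in \cite{KV} and \cite{Hua} write a class as a combination of terms
\begin{equation}\label{eq: monomial}
g_*(c_1(L_1)\cdots c_1(L_r)),
\end{equation}
where $g:T\ra X$ is flat and the $L_i$ are line bundles. This step rests on a resolution theorem for complete bundle-sections \cite[Theorem 1.9]{KV}. One then reduces to very ample $L_i$ and projects a general complete intersection to $X$. Each term contributes its own subvariety. General position makes these subvarieties disjoint, but does not merge them.

The usual way to make a cycle irreducible is to add complete intersections of high degree in $X$. In cobordism this is impossible, already for surfaces in $\bbP^5$, because of the Hodge index theorem (Remark \ref{rem: Hodge index}).

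\subsection{Obtaining irreducible subvarieties}

We first show that finitely many classes can be expressed by terms \eqref{eq: monomial} on a single irreducible $T$, with $g$ smooth outside a subset of arbitrarily large codimension (Theorem \ref{thm: structure}). Each step of the proof is the blow-up of a graph, and raises this codimension by one. The blow-up comes from \cite[Proposition 3.7]{KV}, and the idea of iterating is that of Hironaka's repeated linkage \cite{Hir}. Complete bundle-sections are not needed.

We then blow up $T\times\bbP^1$ inside many fibers, and twist a fixed line bundle by components of these fibers. Each fiber changes the class of a complete intersection by an independent amount, which is a polynomial function of the twist. Certain twists that are far from ample change it by exactly \eqref{eq: monomial}. By taking finite differences, we express this change through very ample twists, which we distribute over different fibers. The resulting complete intersection is irreducible.

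Obstructions coming from the self-intersection formula are used in \cite{Ben}, and Vishik \cite[Proposition 7.4]{Vis} gives obstructions for a cobordism class to be an embedding. The proof of Theorem \ref{intro: sharp} follows the same principle. The subvarieties used for Theorem \ref{intro: middle} are degeneracy loci, as in \cite{Kle}.

\subsection{Organization of the article}

Section \ref{sec: generalities} collects the facts on $\Omega_*$ that we need. Section \ref{sec: pushforwards} contains the structure theorem and a general position result. Theorem \ref{intro: main} is proved in Section \ref{sec: degenerations}, and Theorems \ref{intro: sharp} and \ref{intro: middle} in Section \ref{sec: middle}.

\section{Preliminaries on algebraic cobordism}\label{sec: generalities}

\subsection{The defining relations}

Let $\bbL$ be the Lazard ring. It is generated by the coefficients of the universal formal group law $F(u,v)=\sum a_{ij}u^iv^j$. Over any field, Levine and Morel \cite[Section 2.4]{LM} define graded $\bbL$-modules $\Omega_*(Y)$. They have projective pushforwards and commuting $\bbL$-linear operators $c_1(L)$, which satisfy the projection formula. For $Y$ smooth, we identify a polynomial in these operators with its value on the fundamental class $1_Y$. The following relations hold.
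\begin{itemize}
\item[(Dim)] A product of more than $\dim(Y)$ first Chern classes is zero.
\item[(Sect)] If $D\subset Y$ is a smooth divisor, possibly empty, then $c_1(O(D))=[D\ra Y]$.
\item[(FGL)] $c_1(L\otimes M)=F(c_1(L),c_1(M))$.
\end{itemize}
In particular, for a smooth divisor $D$,
\begin{equation}\label{eq: disjoint}
c_1(L)\,c_1(O(D))=0\quad\text{if } L|_D \text{ is trivial.}
\end{equation}
By construction, $\Omega_*(X)$ is generated over $\bbL$ by the classes $f_*(c_1(L_1)\cdots c_1(L_r))$, where $r\geq 0$ and $f:Y\ra X$ is a morphism from a smooth projective variety. We call them \emph{monomials on $Y$}.

We write $\bbP(V)$ for the bundle of lines in a vector bundle $V$, and often omit pullbacks of bundles from the notation.

\subsection{Computations with first Chern classes}

A map $\phi$ from $\bbZ$ to an abelian group \emph{has degree $\leq K$} if $\sum_j(-1)^j\binom{K+1}{j}\phi(m+j)=0$ for all $m$. The first and last coefficients are $\pm1$. Hence any $K+1$ consecutive values of $\phi$ generate a group containing all its values.

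\begin{lem}\label{lem: differences}
Let $L_1,\dots,L_r,M$ be line bundles on a smooth variety $Y$, and let $P$ be a polynomial over $\bbL$. Then $m\mapsto P(c_1(L_1\otimes M^m),\dots,c_1(L_r\otimes M^m))$ has degree $\leq\dim(Y)$.
\end{lem}

\begin{proof}
On $\bbL[[u_1,\dots,u_r,x]]$, consider the operator
\[
\Delta\psi=\psi(F(u_1,x),\dots,F(u_r,x),x)-\psi .
\]
Since $F(u,x)\equiv u$ modulo $x$, it maps the ideal $(x^j)$ into $(x^{j+1})$. So $\Delta^{\dim(Y)+1}P$ is divisible by $x^{\dim(Y)+1}$. Substitute $u_i=c_1(L_i\otimes M^m)$ and $x=c_1(M)$, and apply (FGL) and (Dim).
\end{proof}

The next two lemmas are due to Levine and Morel (see \cite[Lemma 2.5.11]{LM} for the first). We recall their proofs, which are valid in any characteristic.

\begin{lem}\label{lem: standard}
The classes $[Y\ra X]$, with $Y$ smooth and projective, generate the group $\Omega_*(X)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem: differences}, any monomial is an integral combination of monomials in very ample line bundles. These have the form $[Y\ra X]$ by Bertini's theorem and (Sect). If $H_{ij}\subset\bbP^i\times\bbP^j$ is smooth of bidegree $(1,1)$, then
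\[
[H_{ij}\times Y\ra X]=\sum_{u\leq i,\ v\leq j}a_{uv}[\bbP^{i-u}\times\bbP^{j-v}\times Y\ra X].
\]
By induction on $i+j$, the span of the classes $[Y\ra X]$ is stable under $a_{ij}$, hence under $\bbL$.
\end{proof}

\begin{lem}\label{lem: blow-up formula}
Let $\wt V$ be the blow-up of a smooth variety $V$ along a smooth subvariety $Y$ with normal bundle $N$. Then $[\wt V\ra V]-1_V$ is the pushforward of a class in $\Omega_*(Y)$ which depends only on $N$.
\end{lem}

\begin{proof}
Blow up $Y\times\{0\}$ in $V\times\bbP^1$. The fiber over $0$ is $\wt V+E$, where $E=\bbP(N\oplus O)$. Let $V_\infty$ be the fiber over $\infty$. By (FGL) and \eqref{eq: disjoint}, we have $c_1(O(\wt V))=c_1(O(V_\infty))+c_1(O(-E))$. Write the inverse series of $F$ as $x\chi(x)$. Then the last term is the pushforward of $\chi(c_1(O_E(-1)))$ from $E$. Now push forward to $V$.
\end{proof}

Let $\sim$ be the equivalence relation on vector bundles generated by $V\sim V'\oplus V''$, for exact sequences $0\ra V'\ra V\ra V''\ra 0$. It is compatible with direct sums, pullbacks and twists by line bundles.

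\begin{lem}\label{lem: Segre}
Let $V\sim O^{\oplus a}$ be a vector bundle on a smooth variety $Y$, with $a\geq1$, and let $p:\bbP(V)\ra Y$ be the projection. Then $p_*(c_1(O(1))^{a-1})=1_Y$.
\end{lem}

\begin{proof}
For the trivial bundle this follows from (Sect). It remains to see that the left side is unchanged when an extension $V$ is replaced by $V'\oplus V''$. On $Y\times\bbP^1$, let $\cW=(V\oplus V'(1))/V'$, where $V'$ maps to $V'(1)$ by a linear form vanishing at $0$. This bundle restricts to $V'\oplus V''$ over $0$ and to $V$ over $\infty$. By (Sect), both classes are the pushforward of $c_1(O_{\bbP^1}(1))\,c_1(O_{\bbP(\cW)}(1))^{a-1}$ to $Y$.
\end{proof}

\subsection{Comparison with Chow groups}\label{subsec: Chow}

This subsection is used only in Section \ref{sec: middle}, and here $k=\bbC$. Then $\Omega^*$ is an oriented cohomology theory, with products and Chern classes. We use the following results of \cite{LM}.

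The natural map $\theta:\Omega_*(X)\ra\CH_*(X)$ is surjective with kernel $\bbL_{>0}\cdot\Omega_*(X)$ \cite[Theorem 1.2.19]{LM}. In particular $\Omega_0(X)=\CH_0(X)$.

For an irreducible closed subset $W\subset X$, the kernel $I_W$ of $\Omega_*(X)\ra\Omega_*(X\setminus W)$ is the image of $\Omega_*(W)$. It is generated over $\bbL$ by the class of a resolution of $W$ and by classes of degree $<\dim(W)$. These are the localization sequence and the generalized degree formula \cite[Theorems 3.2.7 and 4.4.7]{LM}.

For $f:Z\ra X$, put $N_f=f^*T_X-T_Z\in K_0(Z)$. Each partition $\lambda$ defines a homomorphism
\[
C_\lambda:\Omega_d(X)\ra\CH_{d-|\lambda|}(X),\qquad [f:Z\ra X]\mapsto f_*\Big(\prod_i c_{\lambda_i}(N_f)\Big),
\]
with $C_\emptyset=\theta$. Together they induce an isomorphism \cite[Theorems 4.1.28 and 4.5.1]{LM}
\begin{equation}\label{eq: rational}
\Omega_d(X)_\bbQ\cong\bigoplus_{|\lambda|\leq d}\CH_{d-|\lambda|}(X)_\bbQ .
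\end{equation}
If $f$ is a closed embedding of codimension $c$, then $N_f$ is a bundle of rank $c$. With the self-intersection formula, this gives
\begin{equation}\label{eq: self-intersection}
C_{(c)}[f]=(\theta[f])^2,\qquad C_{(j)}[f]=0\ \text{ for } j>c.
\end{equation}

\section{Almost smooth pushforwards of products of line bundles}\label{sec: pushforwards}

\subsection{Morphisms with small critical locus}

\begin{Def}
Let $g:T\ra X$ be a morphism from a smooth projective equidimensional variety, and let $\Crit(g)\subset T$ be the closed subset where $g$ is not smooth. We say that $g$ is \emph{$q$-smooth} if $\Crit(g)$ has codimension $\geq q$ in $T$.
\end{Def}

Every such morphism is $0$-smooth.

\begin{lem}\label{lem: blow-up smooth}
Let $g:V\ra X$ be $(q+1)$-smooth. Let $Y\subset V$ be a smooth closed subvariety of positive codimension such that $g|_Y$ is $q$-smooth, and let $\tau:\wt V\ra V$ be its blow-up. Then $g\circ\tau$ is $(q+1)$-smooth.
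\end{lem}

\begin{proof}
The blow-up of a smooth $X$-scheme along a subscheme smooth over $X$ is smooth over $X$. Moreover $\Crit(g)\cap Y\subseteq\Crit(g|_Y)$, as one sees on tangent spaces. Thus $\Crit(g\circ\tau)$ lies in the union of $\tau^{-1}(\Crit(g)\setminus Y)$ and $\tau^{-1}(\Crit(g|_Y))$. The first set has codimension $\geq q+1$. The second has codimension $\geq q$ in the exceptional divisor.
\end{proof}

\begin{lem}\label{lem: Bertini}
Let $g:T\ra X$ be $q$-smooth, with $\dim(T)\geq n+q$. Then a general member $G$ of a very ample linear system on $T$ is smooth, and $g|_G$ is $q$-smooth.
\end{lem}

\begin{proof}
By Bertini's theorem, $G$ is smooth and $G\cap\Crit(g)$ has codimension $\geq q$ in $G$. A point outside $\Crit(g)$ is critical for $g|_G$ only if the equation of $G$, restricted to the fiber of $g$, vanishes there to order two. This imposes $\dim(T)-n+1$ independent conditions. For general $G$, such points therefore form a set of dimension $\leq n-1\leq\dim(G)-q$.
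\end{proof}

\subsection{The structure theorem}

\begin{prop}\label{prop: one step}
Let $f:Y\ra X$ be $q$-smooth, and fix finitely many monomials on connected components of $Y$. Then they are all monomials on a single geometrically irreducible variety $T$, for some $(q+1)$-smooth morphism $g:T\ra X$. One can take $\dim(T)$ arbitrarily large.
\end{prop}

\begin{proof}
Extend the line bundles that occur to all of $Y$, and write each as a difference of very ample ones. We obtain an embedding of $Y$ in a product $P_0$ of projective spaces, of dimension as large as we wish, such that these line bundles extend to $P_0$. Embed $Y$ in $P_0\times X$ using $f$, with normal bundle $N_0$.

A twist of $N_0$ by a line bundle from $P_0$ is globally generated, and so defines a morphism from $Y$ to a Grassmannian $\Gr$. Embed $Y$ in $P_1=P_0\times X\times\Gr$. Then $N_0$ is the restriction of a vector bundle $\cN_0$ on $P_1$. The normal bundle of $Y$ in $P_1$ is an extension of $N_0$ by $T_{\Gr}|_Y$. Choose an exact sequence of vector bundles on $P_1$
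\[
0\ra\cW\ra M^{\oplus a}\ra\cN_0\oplus T_{\Gr}\ra 0,
\]
where $M$ is a line bundle. Let $P=\bbP(\cW\oplus O)$, and embed $P_1$ in $P$ as the section $\bbP(O)$, whose normal bundle is $\cW$. The normal bundle $N$ of $Y$ in $P$ satisfies
\[
N\sim(\cN_0\oplus T_{\Gr}\oplus\cW)|_Y\sim M^{\oplus a}|_Y .
\]

Let $\tau:T\ra P$ be the blow-up of $Y$, with exceptional divisor $E$. The variety $P$ is geometrically irreducible and smooth over $X$. Hence $T$ is geometrically irreducible, and $T\ra X$ is $(q+1)$-smooth by Lemma \ref{lem: blow-up smooth}.

On $E=\bbP(N\otimes M^{-1})$, the bundle $O(1)$ is the restriction of $M(-E)$. Let $Y_j$ be a component of $Y$, and let $E_j$ be the component of $E$ above it. By (Sect) and Lemma \ref{lem: Segre},
\[
\tau_*\big(c_1(O(E_j))\,c_1(M(-E))^{a-1}\big)=[Y_j\ra P].
\]
The given line bundles extend to $P$, so the projection formula concludes the proof.
\end{proof}

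\begin{thm}\label{thm: structure}
Let $\alpha_1,\dots,\alpha_s\in\Omega_d(X)$ and $q\geq 1$. There is a $q$-smooth morphism $g:T\ra X$, with $T$ geometrically irreducible of dimension $\geq n+q$, such that each $\alpha_i$ is an integral combination of monomials on $T$.
\end{thm}

\begin{proof}
By Lemma \ref{lem: standard}, the $\alpha_i$ are combinations of finitely many classes $[Y_j\ra X]$ with $Y_j$ connected of dimension $d$. Start from the $0$-smooth morphism $\bigsqcup Y_j\ra X$ and apply Proposition \ref{prop: one step} $q$ times.
\end{proof}

\begin{rem}
An $n$-smooth morphism has equidimensional fibers, so it is flat. Theorem \ref{thm: structure} therefore contains \cite[Theorem 1.8]{Hua}, and with it \cite[Theorem 1.6]{KV}.
\end{rem}

\subsection{General complete intersections}

\begin{Def}\label{def: irr}
Let $0<d<n$. We denote by $\Omega_d(X)_\irr$ the set of classes $\alpha$ with the following property. For any smooth subvarieties $W_1,\dots,W_v$ of $X$, one can write $\alpha=[f:Z\ra X]$, where
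\begin{enumerate}
\item $Z$ is smooth, projective and geometrically irreducible;
\item $f$ is birational onto its image, and is a closed embedding over the complement of a closed subset of $X$ of dimension $\leq 2d-n$;
\item $f$ is transverse to each $W_j$.
\end{enumerate}
\end{Def}

When $2d<n$, condition (2) says that $f$ is a closed embedding. The dimension count below is the usual one; compare \cite[Proposition 2.1]{KV}.

\begin{prop}\label{prop: general position}
Let $0<d<n$. Let $g:T\ra X$ be $(d+1)$-smooth, with $T$ geometrically irreducible of dimension $d+r$. If $A_1,\dots,A_r$ are very ample, then $g_*(c_1(A_1)\cdots c_1(A_r))\in\Omega_d(X)_\irr$.
\end{prop}

\begin{proof}
Let $Z$ be the intersection of general members of the $|A_i|$, and let $f=g|_Z$. Since $d\geq1$, Bertini's theorem gives (1). By (Sect), $f$ represents the given class. The variety $Z$ lies in $U=T\setminus\Crit(g)$, because $\Crit(g)$ has codimension $>d$. Each $g^{-1}(W_j)\cap U$ is smooth of the expected codimension, and $Z$ meets it transversally. This gives (3).

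The length two subschemes of the fibers of $U\ra X$ form a family of dimension $n+2(d+r-n)$. Containing one of them imposes $2r$ independent conditions on the equations of $Z$. So those contained in $Z$ form a family of dimension $\leq 2d-n$. Let $\Sigma\subset X$ be the closure of its image. Over $X\setminus\Sigma$, the proper morphism $f$ has geometric fibers of length $\leq1$, and hence is a closed embedding. Finally, as $2d-n<d$, a general point of $Z$ lies on none of these subschemes. Thus $f$ is birational onto its image.
\end{proof}

\section{Degenerations and irreducible representatives of cycles in $\Omega_*$}\label{sec: degenerations}

\subsection{A family with many reducible fibers}

Let $0<d<n$. Fix a $(d+1)$-smooth morphism $g:T\ra X$, with $T$ geometrically irreducible of dimension $d+r\geq n+d+1$. Fix also finitely many line bundles on $T$. By Lemma \ref{lem: Bertini}, we can choose smooth, pairwise transverse, very ample divisors $G_1,\dots,G_u$ on $T$, with $u\geq 1$, such that each $g|_{G_i}$ is $(d+1)$-smooth and the subgroup $\Lambda\subseteq\Pic(T)$ that they generate contains the given line bundles.

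For a finite set $S\subset\bbA^1(k)$, we construct a variety $T_S$ from $T\times\bbP^1$ in $u$ steps. At step $i$ we blow up, for each $t\in S$, the copy of $G_i$ in the strict transform of $T\times\{t\}$. This center is a divisor in the strict transform, so the strict transform remains isomorphic to $T$. Let $\pi:T_S\ra\bbP^1$ and $g_S:T_S\ra X$ be the natural morphisms. The variety $T_S$ is smooth, projective and geometrically irreducible, of dimension $K=d+r+1$. By Lemma \ref{lem: blow-up smooth}, the morphism $g_S$ is $(d+1)$-smooth.

For $t\in S$, let $D_t^0\cong T$ be the strict transform of $T\times\{t\}$. For $1\leq i\leq u$, let $D^i_t$ be the total transform of the $i$-th exceptional divisor over $t$. The center of a later step $j$ meets this divisor transversally, along $G_i\cap G_j$. Hence all the $D^i_t$ are smooth. We have
\begin{equation}\label{eq: vertical}
\pi^*(t)=D_t^0+D^1_t+\dots+D^u_t,\qquad O(D^i_t)|_{D^0_t}\cong O_T(G_i)\quad(1\leq i\leq u).
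\end{equation}
For $a=(a^0,\dots,a^u)\in\bbZ^{u+1}$, put $D_t(a)=\sum_i a^iD^i_t$.

Blow-ups over different points of $S$ commute. So for each $t\in S$ there is a morphism $\rho_t:T_S\ra T_{\{t\}}$, which is an isomorphism over $\bbP^1\setminus(S\setminus\{t\})$. Translation by $t$ identifies $T_{\{t\}}$ with $T_{\{0\}}$ over $T$.

\begin{lem}\label{lem: ample}
There exist a line bundle $B=O(mG_1)\boxtimes O(e)$ on $T\times\bbP^1$ and a cube $Q=a^\circ+\{0,\dots,K\}^{u+1}$ in $\bbZ^{u+1}$ with the following property. For every $S$ and every family $(a_t)_{t\in S}$ in $Q$, the line bundle $B(\sum_{t\in S}D_t(a_t))$ is very ample on $T_S$.
\end{lem}

\begin{proof}
The iterated blow-up $T_{\{0\}}$ has an ample line bundle of the form $B'(D_0(a^\circ))$, where $B'=O(mG_1)\boxtimes O(e')$ and $m,e'>0$. Replacing it by a large power, we may assume that $B'(D_0(a))$ is very ample for all $a\in Q$. By \eqref{eq: vertical}, this remains true if we add $(1,\dots,1)$ to $a^\circ$. So we may also assume that $D_0(a)$ is effective for all $a\in Q$. Put $B=B'\otimes O_{\bbP^1}(1)$. It is very ample on $T\times\bbP^1$, which settles the case $S=\emptyset$.

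Let $S\neq\emptyset$ and $A'=B'(\sum_tD_t(a_t))$. For $t\in S$, pull back the sections of $B'(D_t(a_t))$ by $\rho_t$, and multiply them by the canonical section of the effective divisor $\sum_{t'\neq t}D_{t'}(a_{t'})$. The resulting sections of $A'$ embed $\pi^{-1}(\bbP^1\setminus(S\setminus\{t\}))$. Every fiber of $\pi$ lies in one of these open sets. Hence $|A'|$ has no base points and embeds every fiber of $\pi$. Together with $\pi$ it defines a closed embedding of $T_S$, so $A'\otimes O_{\bbP^1}(1)$ is very ample.
\end{proof}

We fix $B$ and $Q$ from now on, and write $\ba=(a_0,\dots,a_r)$ for an element of $(\bbZ^{u+1})^{r+1}$.

\begin{prop}\label{prop: additivity}
There exist a class $\beta\in\Omega_d(X)$ and a map $\mu:(\bbZ^{u+1})^{r+1}\ra\Omega_d(X)$ such that
\begin{equation}\label{eq: additivity}
g_{S*}\prod_{l=0}^r c_1\Big(B\big(\textstyle\sum_{t\in S}D_t(a_{l,t})\big)\Big)=\beta+\displaystyle\sum_{t\in S}\mu(\ba_t)
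\end{equation}
for every finite set $S$ and every family $\ba_t=(a_{0,t},\dots,a_{r,t})$ indexed by $S$.
\end{prop}

\begin{proof}
On $T_S$, put $b=c_1(B)$ and $x^i_t=c_1(O(D^i_t))$. By (FGL), we have $c_1(B(D_t(a)))=b+y_t(a)$, where $y_t(a)$ is a power series in $b,x^0_t,\dots,x^u_t$. Its coefficients depend only on $a$, and each of its terms is divisible by some $x^i_t$. By \eqref{eq: disjoint}, we have $x^i_tx^j_{t'}=0$ for $t\neq t'$. Therefore the $l$-th factor in \eqref{eq: additivity} equals $b+\sum_ty_t(a_{l,t})$, and the product equals
\begin{equation}\label{eq: expansion}
b^{r+1}+\sum_{t\in S}\Big(\prod_{l=0}^r\big(b+y_t(a_{l,t})\big)-b^{r+1}\Big).
\end{equation}

Consider the summand indexed by $t$. Each of its terms is divisible by some $x^i_t$. By (Sect), its pushforward to $X$ depends only on the morphisms $D^i_t\ra X$ and on the restrictions of $B$ and of the $O(D^j_t)$ to the $D^i_t$. Using $\rho_t$ and translation, these data are the same as for $S=\{0\}$. So the pushforward is a class $\mu'(\ba_t)$ depending only on $\ba_t$.

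It remains to compute $g_{S*}(b^{r+1})$. Let $\beta$ be its value for $S=\emptyset$. By Lemma \ref{lem: blow-up formula} and the projection formula, blowing up the $i$-th center over $t$ adds a class $\delta_i$. This class depends only on the morphism $G_i\ra X$, on the restriction of $B$, and on the normal bundle of the center. Again these data do not depend on $S$ or $t$. Thus $g_{S*}(b^{r+1})=\beta+|S|\sum_i\delta_i$, and we take $\mu=\mu'+\sum_i\delta_i$.
\end{proof}

\begin{prop}\label{prop: generation}
The subgroup $\Gamma\subseteq\Omega_d(X)$ generated by the finite set $\mu(Q^{r+1})$ contains $g_*(c_1(L_1)\cdots c_1(L_r))$ for all $L_1,\dots,L_r\in\Lambda$.
\end{prop}

\begin{proof}
Take $S=\{0\}$ in \eqref{eq: additivity}. By Lemma \ref{lem: differences}, the map $\mu$ has degree $\leq K$ in each of its integer variables. Treating the variables one at a time, we find that $\Gamma$ contains all the values of $\mu$.

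Let $D=D^0_0\cong T$. We have $B|_D\in\Lambda$. By \eqref{eq: vertical}, we can choose $\ba$ so that $L=B(D_0(a_0))$ is trivial on $D$, and so that $B(D_0(a_l))|_D\cong L_l$ for $1\leq l\leq r$. Let $\ba'$ be obtained from $\ba$ by adding $(1,0,\dots,0)$ to $a_0$. This replaces $L$ by $L(D)$. By (FGL) and \eqref{eq: disjoint}, we have $c_1(L(D))=c_1(L)+c_1(O(D))$. Hence
\[
\mu(\ba')-\mu(\ba)=g_{S*}\Big(c_1(O(D))\prod_{l=1}^rc_1\big(B(D_0(a_l))\big)\Big)=g_*(c_1(L_1)\cdots c_1(L_r)).\qedhere
\]
\end{proof}

\subsection{Irreducible representatives}

The following statement contains Theorem \ref{intro: main}.

\begin{thm}\label{thm: main}
Let $0<d<n$ and $\alpha_1,\dots,\alpha_s\in\Omega_d(X)$. There exist $\beta,\gamma\in\Omega_d(X)$ such that
\[
\beta+\ell\gamma+m_1\alpha_1+\dots+m_s\alpha_s\in\Omega_d(X)_\irr
\]
for all integers $\ell\geq0$ and $m_1,\dots,m_s\in[-\ell,\ell]$. In particular, every class in $\Omega_d(X)$ is a difference of two elements of $\Omega_d(X)_\irr$.
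\end{thm}

\begin{proof}
Apply Theorem \ref{thm: structure} with $q=d+1$. Carry out the construction above for the resulting morphism $g:T\ra X$ and the line bundles occurring in the expressions of the $\alpha_i$. Let $\mathcal M\subseteq\Omega_d(X)$ be the monoid generated by $\mu(Q^{r+1})$.

Since $k$ is infinite, the set $S$ can have any finite cardinality. Thus every element of $\beta+\mathcal M$ has the form \eqref{eq: additivity} with all $a_{l,t}\in Q$. By Lemma \ref{lem: ample} and Proposition \ref{prop: general position}, applied to $g_S$, we get $\beta+\mathcal M\subseteq\Omega_d(X)_\irr$.

By Proposition \ref{prop: generation}, we can write $\alpha_i=\alpha_i^+-\alpha_i^-$ with $\alpha_i^\pm\in\mathcal M$. Put $\gamma=\sum_i(\alpha_i^++\alpha_i^-)$. Then
\[
\ell\gamma+\sum_im_i\alpha_i=\sum_i\big((\ell+m_i)\alpha_i^++(\ell-m_i)\alpha_i^-\big)\in\mathcal M .
\]
For the last assertion, write $\alpha_1=(\beta+\gamma+\alpha_1)-(\beta+\gamma)$.
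\end{proof}

When $2d<n$, we can choose the second subvariety transverse to the first, and they are then disjoint.

\section{Smoothability in and above the middle dimension}\label{sec: middle}

In this section $k=\bbC$ and $d\geq 1$.

\subsection{Optimality}

Let $\epsilon\in\Omega_d(X)$ be the class of a constant morphism $(\bbP^1)^d\ra X$ with image $x$. Its virtual normal bundle has total Chern class $\prod_i(1-2h_i)$, where $h_i$ is the point class of the $i$-th factor. Hence
\begin{equation}\label{eq: epsilon}
\theta(\epsilon)=0,\qquad C_{(d)}(\epsilon)=(-2)^d[x].
\end{equation}

\begin{thm}\label{thm: sharp}
Suppose that $2d\geq n$.
\begin{enumerate}
\item The class $\epsilon$ is not a difference of two smooth subvarieties, connected or not. If $2d>n$, no nonzero multiple of $\epsilon$ is smoothable.
\item Suppose that $c=n-d>0$, and let $X=X_0\times\bbP^{d-c}$, where $X_0\subset\bbP^{2c+1}$ is a very general quintic. Then $\Omega_d(X)$ is not generated by morphisms which are closed embeddings over the complement of a closed subset $\Sigma\subset X$ of dimension $<2d-n$.
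\end{enumerate}
\end{thm}

\begin{proof}
(1) If $2d>n$, then $C_{(d)}$ vanishes on smoothable classes by \eqref{eq: self-intersection}, and we conclude by \eqref{eq: epsilon}. If $2d=n$ and $\epsilon=[Z]-[Z']$, then $\theta[Z]=\theta[Z']$. So $C_{(d)}(\epsilon)=0$ by \eqref{eq: self-intersection}, which contradicts \eqref{eq: epsilon}.

(2) Let $f$ be such a morphism. Restriction to $X\setminus\Sigma$ is injective on $\CH^{2c}(X)=\CH_{2d-n}(X)$. Therefore $C_{(c)}[f]=(\theta[f])^2$ still holds. By the Noether--Lefschetz theorem, an algebraic class in $H^{2c}(X_0,\bbZ)$ is a rational multiple of $h^c$, where $h$ is the hyperplane class. It is an integral multiple, because $\deg(h^{2c})=5$ is squarefree. Hence the restriction of $C_{(c)}[f]$ to $X_0\times\{\mathrm{pt}\}$ has degree divisible by $5$. For the projection of $(\bbP^1)^c\times\bbP^{d-c}$ onto $\{x\}\times\bbP^{d-c}$, this degree is $(-2)^c$.
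\end{proof}

\begin{rem}\label{rem: Hodge index}
In Theorem \ref{intro: main}, the subvariety that is subtracted cannot in general be a complete intersection in $X$, or a union of such. Take $X=\bbP^5$ and $d=2$. Suppose that $[Z]=\epsilon+\sum_i[Z_i]$, where $Z$ is a smooth irreducible surface and the $Z_i$ are smooth complete intersections of degree $\delta_i$ with canonical class $k_ih$. On $Z$ we then have $h^2=\sum\delta_i$, $hK_Z=\sum k_i\delta_i$ and $K_Z^2=8+\sum k_i^2\delta_i$. The Cauchy--Schwarz inequality gives $(hK_Z)^2<h^2K_Z^2$, contrary to the Hodge index theorem.
\end{rem}

\subsection{Degeneracy loci}

Let $Y$ be a smooth connected projective variety and $c\geq1$. Let $\cE\neq0$ and $\cF$ be vector bundles on $Y$ such that $\xi=\cF-\cE\in K_0(Y)$ has rank $c-1$. Every class of rank $c-1$ has this form. With $p:\bbP(\cE)\ra Y$ the projection, we put
\[
\Phi(\cE,\cF)=p_*\,\ctop(\cF(1))\in\Omega^c(Y).
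\]

\begin{prop}\label{prop: degeneracy}
\begin{enumerate}
\item If $\dim(Y)\leq 2c+1$, then $\Phi(\cE,\cF)$ is smoothable.
\item The class $C_\lambda\Phi(\cE,\cF)$ is obtained by expanding
\begin{equation}\label{eq: characteristic}
\prod_i\Big(\sum_{l=0}^{\lambda_i}\binom{c-1-l}{\lambda_i-l}c_l(\xi)\,t^{\lambda_i-l}\Big)\in\CH^*(Y)[t]
\end{equation}
and replacing $t^j$ by $c_{c+j}(\xi)$ for every $j\geq0$.
\item For finitely many pairs $(\cE,\cF)$ with the same $c$, the classes $\Phi(\cE,\cF)$ are given by one polynomial over $\bbL$, without constant term, in the cobordism Chern classes of $\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume first that $\cE^\vee\otimes\cF$ is globally generated. A general map $\cE\ra\cF$ induces a transverse section of $\cF(1)$, whose zero locus $Z$ represents $\ctop(\cF(1))$ by \cite[Proposition 2.12]{Hua}. The fibers of $f:Z\ra Y$ are the projectivized kernels. The kernel has dimension $\geq2$ only in codimension $2(c+1)$. So $f$ is an embedding if $\dim(Y)\leq2c+1$, which gives (1).

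The Euler sequence gives $N_f=\xi\otimes O(1)+O$. Thus $\prod_i c_{\lambda_i}(N_f)$ is \eqref{eq: characteristic} with $t=c_1(O(1))$. Since $\sum_j p_*(t^j)=c(\cE)^{-1}$, we have $p_*(t^j\ctop(\cF(1)))=c_{c+j}(\xi)$ in the Chow ring. This gives (2).

In general, replace $\cF$ by $\cF\otimes H^m$ with $H$ ample. By the splitting principle and Lemma \ref{lem: differences}, the map $m\mapsto\Phi(\cE,\cF\otimes H^m)$ has finite degree. So does the expression in (2). Assertions (1) and (2) hold for all large $m$, and therefore for $m=0$.

For (3), we pull back to an affine torsor under a vector bundle on $Y$ (Jouanolou's trick). This does not change $\Omega^*$. For any bundle $\cG$, the subvariety $\bbP(\cE)\subset\bbP(\cE\oplus\cG)$ is the zero locus of a transverse section of $\cG(1)$. Hence $\Phi(\cE,\cF)=\Phi(\cE\oplus\cG,\cF\oplus\cG)$. As the base is affine, we may thus assume that $\cE=O^{\oplus e}$, with the same $e$ for all the pairs. Then $\ctop(\cF(1))$ is a universal polynomial in $c_1(O(1))$ and the classes $c_i(\cF)=c_i(\xi)$. Pushing forward along $\bbP^{e-1}$ gives the required polynomial. Its constant term is the pushforward of $c_1(O(1))^{e+c-1}=0$.
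\end{proof}

\subsection{The middle dimension with rational coefficients}

From now on $n=2d$. By \eqref{eq: self-intersection}, the map $C_{(d)}$ sends $\Omega_d(X)_\sm$ into $R(X)$. We call a class \emph{$\bbQ$-smoothable} if it lies in the $\bbQ$-span of the smoothable classes.

\begin{thm}\label{thm: rational}
The map $C_{(d)}:(\Omega_d(X)/\Omega_d(X)_\sm)_\bbQ\ra(\CH_0(X)/R(X))_\bbQ$ is surjective, and it is bijective if $d\leq3$. If a divisor class $h$ satisfies $\CH^{d+j}(X)_\bbQ=h^j\CH^d(X)_\bbQ$ for all $j\geq0$, then both groups vanish.
\end{thm}

\begin{proof}
Surjectivity follows from \eqref{eq: epsilon}.

Let $\dim(Y)\leq 2c+1$, and let $x_i\in\CH^i(Y)_\bbQ$ for $i\geq1$. The Chern character is a rational isomorphism. So for every sufficiently divisible $m$, some $\xi\in K_0(Y)$ of rank $c-1$ has rational Chern classes $m^ix_i$. Using \eqref{eq: rational}, define $\Phi(x)\in\Omega^c(Y)_\bbQ$ by substituting $x_i$ for $c_i(\xi)$ in Proposition \ref{prop: degeneracy}(2). The class $\Phi((m^ix_i)_i)$ is a polynomial in $m$, and is $\bbQ$-smoothable for infinitely many $m$. Hence $\Phi(x)$ is $\bbQ$-smoothable. So is each coefficient of $\Phi((u_ix_i)_i)$, viewed as a polynomial in rational variables $u_i$. We use this in two ways.

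(a) Take $Y=X$, $c=d$, and $x_i=0$ for $i>d$. Then $C_\lambda\Phi(x)=x_d\prod_ix_{\lambda_i}$, and distinct partitions give distinct monomials in the $u_i$. So for each $\lambda$ there is a $\bbQ$-smoothable class whose $\lambda$-component in \eqref{eq: rational} is $x_d\prod_ix_{\lambda_i}$ and whose other components vanish. For $\lambda=(d)$, these elements span $R(X)_\bbQ$. Any other partition with $|\lambda|\leq d$ has all its parts $<d$, and taking $x_i=h^i$ for $i<d$ gives all of $h^{|\lambda|}\CH^d(X)_\bbQ$. Since $h^d\CH^d(X)\subseteq R(X)$, this proves the last assertion.

(b) Take $x_{c+j}=z$ for some $j\geq1$, let the other $x_i$ vanish, and extract the term linear in $z$. We get a $\bbQ$-smoothable class on $Y$ with $\lambda$-component $\prod_i\binom{c-1}{\lambda_i}z$ if $|\lambda|=j$, and $0$ otherwise.

Now let $d\leq3$. We can apply (b) with $Y=X$ and $c=d$. If $d=3$, we can also apply it with $c=2$ on a smooth hypersurface $Y\subset X$, and push forward to $X$. After pushing forward, the components with $|\lambda|\leq j$ are given by the same formula. The groups $\CH_0(X)$ and $\CH_1(X)$ are generated by points and smooth curves (Theorem \ref{thm: main}), and on a sixfold each of these lies on a smooth hypersurface. So for $j=2,3$, this second construction is available for every $z\in\CH_{3-j}(X)_\bbQ$. The coefficients are as follows.
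\[
\begin{array}{c|c|cc|ccc}
\lambda&(1)&(1,1)&(2)&(1,1,1)&(2,1)&(3)\\\hline
c=3&2&4&1&8&2&0\\
c=2&1&1&0&1&0&0
\end{array}
\]

Let $\alpha\in\Omega_d(X)_\bbQ$ satisfy $C_{(d)}\alpha\in R(X)_\bbQ$. This condition is preserved when we subtract $\bbQ$-smoothable classes. We remove the components of $\alpha$ in order of increasing $|\lambda|$. The components $\emptyset$ and $(d)$ are removed by (a). For $d=2$, the row $c=2$ removes $(1)$ and $(1,1)$. For $d=3$, the row $c=3$ removes $(1)$, and the other components are removed because the matrices $\left(\begin{smallmatrix}4&1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}8&2\\1&0\end{smallmatrix}\right)$ are invertible. By \eqref{eq: rational}, the class $\alpha$ is $\bbQ$-smoothable.
\end{proof}

\begin{rem}
For a general Calabi--Yau hypersurface $X\subset\bbP^{2d+1}$, Voisin \cite{Voi} proves that $R(X)_\bbQ$ has dimension one. The space $\CH_0(X)_\bbQ$ is larger, since $X$ carries a nonzero holomorphic form of top degree. So for every $d\geq 1$, smoothability in the middle dimension can fail even rationally.
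\end{rem}

\subsection{Surfaces and fourfolds}

Put $\nu=[\bbP^1]$ if $d=1$, and $\nu=[\bbP^2]-[\bbP^1]^2$ if $d=2$. Recall that $\bbL_1$ is generated by $[\bbP^1]=-a_{11}$, and that $[\bbP^2]$ and $[\bbP^1]^2$ form a basis of $\bbL_2$. For $\sigma\in\bbL_2$ and $z\in\CH_0(X)$, the classes $C_{(1,1)}(\sigma z)$ and $C_{(2)}(\sigma z)$ are the multiples of $z$ by the two normal Chern numbers of $\sigma$. These numbers are $(9,6)$ for $[\bbP^2]$, $(8,4)$ for $[\bbP^1]^2$, and $(1,2)$ for $\nu$.

\begin{thm}\label{thm: integral}
If $d\leq2$, multiplication by $\nu$ induces an isomorphism
\[
\CH_0(X)/R(X)\cong\Omega_d(X)/\Omega_d(X)_\sm .
\]
\end{thm}

\begin{proof}
We first show that $z\in R(X)$ if $\nu z$ is smoothable. Write $\nu z=\sum_i\pm[Z_i]$ with $Z_i$ smooth, and put $z_i=\theta[Z_i]$. Applying $\theta$ gives $\sum\pm z_i=0$, and squaring gives $\sum z_i^2\in2R(X)$. Applying $C_{(d)}$ gives $\pm2z=\sum\pm z_i^2\in2R(X)$. So $z$ lies in $R(X)$ up to a torsion class. Let $h$ be ample. By Rojtman's theorem \cite{Roj}, the torsion of $\CH_0(X)$ injects into the Albanese variety. By the hard Lefschetz theorem, multiplication by $h^{n-1}$ induces an isogeny from $\Pic^0(X)$ to the Albanese variety, and an isogeny is surjective on torsion points. Hence every torsion class lies in $h^{n-1}\Pic^0(X)\subseteq R(X)$.

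It remains to prove that
\begin{equation}\label{eq: to prove}
\Omega_d(X)=\Omega_d(X)_\sm+\nu\,\CH_0(X)\qquad\text{and}\qquad\nu R(X)\subseteq\Omega_d(X)_\sm .
\end{equation}

Let $d=1$. Each $c_1(L)$ is smoothable by Lemma \ref{lem: differences} and Bertini's theorem, and the kernel of $\theta$ is $\nu\,\CH_0(X)$. This gives the first assertion. The second follows from $c_1(L)+c_1(M)-c_1(L\otimes M)=\nu\,c_1(L)c_1(M)$.

Let $d=2$. For $\eta\in K_0(X)$ of rank $0$, write $1+\eta=\cF-\cE$ and put $\Phi(\eta)=\Phi(\cE,\cF)$. By Proposition \ref{prop: degeneracy}, this class is smoothable, and with $c_i=c_i(\eta)$ we have
\[
\theta\Phi(\eta)=c_2,\quad C_{(1)}\Phi(\eta)=c_1c_2+c_3,\quad C_{(1,1)}\Phi(\eta)=c_1^2c_2+2c_1c_3+c_4,\quad C_{(2)}\Phi(\eta)=c_2^2 .
\]
Let $W\subset X$ be irreducible of codimension $j\geq2$. Then $c_i(O_W)=0$ for $0<i<j$, and $c_j(O_W)=(-1)^{j-1}(j-1)![W]$ \cite[Example 15.3.1]{Ful}. The cobordism Chern classes of $O_W$ lie in the ideal $I_W$ of Section \ref{subsec: Chow}. By Proposition \ref{prop: degeneracy}(3), so does $\Phi(O_W)$.

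Taking $W$ to be a surface shows that $\Omega_2(X)_\sm$ surjects onto $\CH_2(X)$. If $W$ is a smooth curve, then $\Phi(O_W)\equiv m[\bbP^1][W]$ modulo $\bbL_2\cdot\CH_0(X)$ for some integer $m$. Applying $C_{(1)}$ gives $2[W]=-2m[W]$, so $m=-1$. Smooth curves generate $\Omega_1(X)$, and hence
\[
\Omega_2(X)=\Omega_2(X)_\sm+\bbL_2\cdot\CH_0(X).
\]
If $W$ is a point, then $\Phi(O_W)=\sigma[W]$, where $\sigma\in\bbL_2$ is the element with numbers $(-6,0)$. Thus $\sigma\,\CH_0(X)\subseteq\Omega_2(X)_\sm$. The pairs $(-6,0),(1,2)$ and $(9,6),(8,4)$ both have determinant $-12$, so $\sigma$ and $\nu$ form a basis of $\bbL_2$. This proves the first assertion of \eqref{eq: to prove}.

By Chow's moving lemma, $R(X)$ is generated by classes $z=[W]\cdot[W']$, where $W$ and $W'$ are irreducible surfaces with finite nonempty intersection. Such a class has positive degree. Consider the smoothable class
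\[
\kappa=\Phi(O_W+O_{W'})-\Phi(O_W)-\Phi(O_{W'}).
\]
By Proposition \ref{prop: degeneracy}(3) and the Whitney formula, it lies in $I_W\cdot I_{W'}$. On a fourfold, the product of a class of degree $\leq 1$ with a class of degree $\leq2$ vanishes. Hence $\kappa=(a\sigma+b\nu)z$ for some integers $a$ and $b$. Applying $C_{(2)}$ gives
\[
2bz=([W]+[W'])^2-[W]^2-[W']^2=2z,
\]
so $b=1$. Therefore $\nu z=\kappa-a\sigma z$ is smoothable.
\end{proof}

For example, the quotient $\Omega_2(X)/\Omega_2(X)_\sm$ vanishes for $\bbP^4$ and for a cubic fourfold containing a plane. It is $\bbZ/3$ for a very general cubic fourfold.

\begin{thebibliography}{HRT74}

\bibitem[Ben24]{Ben} O. Benoist, \emph{On the subvarieties with nonsingular real loci of a real algebraic variety}, Geom. Topol. \textbf{28} (2024); arXiv:2005.06424.

\bibitem[BH61]{BH} A. Borel and A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France \textbf{89} (1961).

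\bibitem[Ful98]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[HRT74]{HRT} R. Hartshorne, E. Rees and E. Thomas, \emph{Nonsmoothing of algebraic cycles on Grassmann varieties}, Bull. Amer. Math. Soc. \textbf{80} (1974).

\bibitem[Hir68]{Hir} H. Hironaka, \emph{Smoothing of algebraic cycles of small dimensions}, Amer. J. Math. \textbf{90} (1968).

\bibitem[Hua26]{Hua} C. Huang, \emph{Smoothing low-dimensional cycles in algebraic cobordism}, arXiv:2605.04347.

\bibitem[Kle69]{Kle} S. Kleiman, \emph{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[Kol24]{Kol} J. Koll\'ar, \emph{Smoothing algebraic cycles below the middle dimension}, lecture notes, 2024.

\bibitem[KV24]{KV} J. Koll\'ar and C. Voisin, \emph{Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension}, Ann. of Math. \textbf{200} (2024); arXiv:2311.04714.

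\bibitem[LM07]{LM} M. Levine and F. Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem[Roj80]{Roj} A. Rojtman, \emph{The torsion of the group of $0$-cycles modulo rational equivalence}, Ann. of Math. \textbf{111} (1980).

\bibitem[Vis16]{Vis} A. Vishik, \emph{Symmetric operations for all primes and Steenrod operations in algebraic cobordism}, Compos. Math. \textbf{152} (2016); arXiv:1309.5644.

\bibitem[Voi12]{Voi} C. Voisin, \emph{Chow rings and decomposition theorems for families of $K3$ surfaces and Calabi--Yau hypersurfaces}, Geom. Topol. \textbf{16} (2012); arXiv:1102.1607.

\end{thebibliography}

\end{document}
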